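# The planar XY model mixes at a power-law rate under all boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the XY model in a box of $\mathbb Z^2$ of radius $n$ with an arbitrary boundary condition. At every temperature, the influence of the boundary on the center decays like a power of $n$. In the Berezinskii–Kosterlitz–Thouless phase, the exponent is that of the magnetization under a constant boundary condition. The mean spin current at the center is at most $n^{-1+o(1)}$, which is sharp in that phase. The main tool is a Harnack inequality valid for all bounded ferromagnetic couplings.

## 1. Introduction

A configuration of the **XY model** assigns an angle $\theta_x\in\mathbb R/2\pi\mathbb Z$ to each $x\in\mathbb Z^2$. Fix $\beta>0$ and couplings $J_e\in[0,\beta]$ on the nearest-neighbor edges. For a finite set $D$ and a configuration $\psi$, let $\mu^\psi_D$ be the probability measure on configurations equal to $\psi$ off $D$ with density proportional to
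$$\exp\Big(\sum_{xy\text{ meeting }D}J_{xy}\cos(\theta_x-\theta_y)\Big).$$
A **Gibbs measure** is a measure with these conditional laws. The model is **homogeneous** if $J\equiv\beta$.

For the homogeneous model there is $\beta_c\in(0,\infty)$ such that the infinite-volume free two-point function decays exponentially for $\beta<\beta_c$ and is at least $1/(8|x|)$ for $\beta\ge\beta_c$ [10, Theorem 1]. The latter range is the Berezinskii–Kosterlitz–Thouless (**BKT**) phase.

Let $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ and $\Lambda_n(x)=x+\Lambda_n$. Define
$$\delta_{r,n}=\sup_{\psi,\psi'}\operatorname{dist}_{\rm TV}\big(\mu^\psi_{\Lambda_n}|_{\Lambda_r},\,\mu^{\psi'}_{\Lambda_n}|_{\Lambda_r}\big),\qquad m_n=\mu^0_{\Lambda_n}(\cos\theta_0),$$
where $\nu(F)$ denotes an expectation. Comparing the constant boundary conditions $0$ and $\pi$ gives $\delta_{r,n}\ge m_n$. Our main result bounds $\delta_{r,n}$ from above.

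**Theorem 1.1.** *In the homogeneous model, for every $\beta>0$ there are $C,\alpha>0$ such that*
$$\delta_{r,n}\le e^{C(\log n)^{4/5}}(r/n)^\alpha\qquad\text{for all }1\le r\le n.\tag{1.1}$$
*If $\beta\ge\beta_c$, then for every fixed $r\ge1$,*
$$\limsup_{n\to\infty}\frac{\log\delta_{r,n}}{\log n}=\limsup_{n\to\infty}\frac{\log m_n}{\log n}.\tag{1.2}$$

In the BKT phase $m_n\ge cn^{-1/2}$, so a power law is the true rate. By (1.2), no boundary condition beats the exponent of the constant ones. If $m_n=n^{-\zeta+o(1)}$ with $\zeta<1/2$, the proof gives $\delta_{r,n}\asymp m_n$. The asymptotics of $m_n$ at $\beta_c$ announced in [18] would thus yield $\delta_{r,n}\asymp n^{-1/8}(\log n)^{1/16}$ there. The bound (1.1) also implies that the Gibbs measure is unique.

The difficulty lies with rotation-invariant observables. A winding boundary condition forces vortices into the box, and we must bound the chance that one sits near the origin. The natural observable for this is the spin current. With $e_1=(1,0)$, set
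$$j_n=\sup_\psi\big|\mu^\psi_{\Lambda_n}(\sin(\theta_0-\theta_{e_1}))\big|.$$

**Theorem 1.2.** *In the homogeneous model, for every $\beta>0$ there is $C$ such that $j_n\le e^{C(\log n)^{4/5}}/n$ for $n\ge2$. If $\beta\ge\beta_c$, then $j_n\ge c/n$ for some $c>0$.*

The method also applies without homogeneity.

**Theorem 1.3.** *For any couplings in $[0,\beta]$, the number of extremal Gibbs measures is at most a constant depending only on $\beta$. If the couplings are random with a translation-invariant law, then $\mathbb E\,\delta_{r,n}$ satisfies (1.1), and almost surely there is a unique Gibbs measure.*

This covers the model on a percolation configuration, studied in [8]. We do not determine whether the factor $e^{C(\log n)^{4/5}}$ can be removed.

**Related results.** Every Gibbs measure is rotation invariant [9], spin correlations obey a power-law upper bound [16], and they obey a power-law lower bound at low temperature [12, 10]. Bricmont, Fontaine and Landau [3] proved that the homogeneous model has only one translation-invariant Gibbs measure; see also [17, 11]. That result concerns spatial averages and gives no rate for a given boundary condition at a given point. For $\beta<\beta_c$, D'Alimonte and Lammers [7] proved exponential mixing between constant boundary conditions. We know of no earlier rate for general boundary conditions in the BKT phase. For the planar Ising model, a quantitative theorem for arbitrary boundary conditions is due to Coquille and Velenik [6].

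We use the cluster representation of Chayes [4], who proved its FKG property and related crossings to twisted partition functions. Comparing boundary conditions through monotonicity of absolute values, scale after scale, also yields power-law mixing for 3-colorings with boundary conditions of bounded oscillation [20]. Our bound on the number of crossing clusters adapts Aizenman [1]. Deducing finiteness from slow growth at a good scale is an idea familiar from harmonic functions [5].

## 2. A Harnack inequality

Below, $C,c,\alpha$ denote positive constants that depend only on $\beta$ and may change between occurrences. The integer $n$ is large and $t=\log n$. Couplings are arbitrary in $[0,\beta]$ unless stated otherwise.

The key statement is that, away from the boundary, one measure dominates all boundary conditions at a subpolynomial cost.

**Theorem 2.1.** *There are an integer $n'\in[ne^{-Ct^{4/5}},n)$, not depending on $J$, and a probability measure $\Pi$ such that, for every $\psi$ and every event $E$ determined by the spins in $\Lambda_{n'+1}$,*
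$$\mu^\psi_{\Lambda_n}(E)\le e^{Ct^{4/5}}\Pi(E)+e^{-t^{3/2}}.$$

This lets us exchange a supremum over boundary conditions with a spatial average.

**Corollary 2.2.** *Let $B$ be a finite nonempty set. For $x\in B$, let $\mathcal F_x$ be a family of $[-1,1]$-valued functions of the spins in $\Lambda_{n'}$, and put $\Phi_x(\nu)=\sup_{F\in\mathcal F_x}|\nu(F)|$. Then*
$$\frac1{|B|}\sum_{x\in B}\sup_\psi\Phi_x(\mu^\psi_{\Lambda_n})\le e^{Ct^{4/5}}\sup_\psi\frac1{|B|}\sum_{x\in B}\Phi_x(\mu^\psi_{\Lambda_{n'}})+e^{-t^{3/2}}.$$

*Proof.* By the Gibbs property and Theorem 2.1,
$$\Phi_x(\mu^\psi_{\Lambda_n})\le\int\Phi_x(\mu^\theta_{\Lambda_{n'}})\,d\mu^\psi_{\Lambda_n}(\theta)\le e^{Ct^{4/5}}\int\Phi_x(\mu^\theta_{\Lambda_{n'}})\,d\Pi(\theta)+e^{-t^{3/2}}.$$
The right side does not depend on $\psi$. Average it over $x$. ∎

## 3. Proof outline

### 3.1. The cluster representation

Let $V=\Lambda_n$, and let $P$ be the **free** measure, which uses only the edges inside $V$. The density of each $\mu^\psi_V$ with respect to $P$ lies between $e^{-Cn}$ and $e^{Cn}$. Write
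$$\cos\theta_x=a_x\sigma_x,\qquad\sin\theta_x=b_x\tau_x,\qquad a_x=\cos u_x,\quad b_x=\sin u_x,$$
with $u_x\in[0,\pi/2]$ and signs $\sigma_x,\tau_x$.

Given $\theta$, declare an edge $xy$ of $V$ **$\sigma$-open** with probability $(1-e^{-2J_{xy}a_xa_y})\mathbf 1_{\sigma_x=\sigma_y}$. Define $\tau$-open edges likewise using $b$ and $\tau$, all choices being independent. Call the bond configurations $\omega^\sigma,\omega^\tau$. In the joint density, a $\sigma$-closed edge has weight $e^{-J_{xy}a_xa_y}$ and a $\sigma$-open edge has weight $2\sinh(J_{xy}a_xa_y)\mathbf 1_{\sigma_x=\sigma_y}$. The same holds for $\tau$.

We keep the names $P$ and $\mu^\psi_V$ for the extended measures. For $A\subset V$, let $X_A$ consist of $u$ on $A$ and both bond configurations on the edges inside $A$. Thus $X_A$ **contains no signs**. Under $P$, given $X_V$, the signs of the $\sigma$-clusters and $\tau$-clusters are independent and uniform.

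### 3.2. Preliminary results

For a set $H$ of edges and a set $W$ of pairs of vertices, called a **wiring**, let
$$I(a,H,W)=\sum_{\sigma\in\{\pm1\}^V}\ \prod_{\{x,y\}\in W}\mathbf 1_{\sigma_x=\sigma_y}\ \exp\Big(\sum_{xy\in H}J_{xy}a_xa_y\sigma_x\sigma_y\Big).$$
An **environment** $\xi$ for $U\subset V$ consists of the values of $a$ off $U$, edge sets $H^\sigma,H^\tau$, and wirings $W^\sigma,W^\tau$ of $V\setminus U$.

The measure $Q^\xi$ first samples $u$ on $U$ with density proportional to
$$\mathcal W(a_U,\xi)=I(a,H^\sigma,W^\sigma)\,I(b,H^\tau,W^\tau).$$
It then samples $\omega^\sigma$ and $\omega^\tau$ independently from the two corresponding FK-Ising measures.

Let $H_U$ be the set of edges meeting $U$, and call $\xi$ **full** if $H^\sigma=H^\tau=H_U$. Given $X_{V\setminus U}$, the remaining unsigned variables under $P$ have law $Q^\xi$ for a full $\xi$, wired by the revealed open edges.

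We order configurations and environments so that $a,\omega^\sigma,H^\sigma,W^\sigma$ increase and $\omega^\tau,H^\tau,W^\tau$ decrease. The next lemma is essentially from [4].

**Lemma 3.1.** *The function $\mathcal W$ is log-supermodular in $(a_U,\xi)$, and remains so after any coordinates of $u$ are integrated out. The measure $Q^\xi$ is positively associated and stochastically increasing in $\xi$. Reweighting it by a decreasing function of $a_U$ makes it stochastically smaller.*

*Proof.* Give each edge the coupling $h_{xy}J_{xy}a_xa_y$ with $h_{xy}\in[0,1]$, and give each pair an extra coupling $\lambda_{xy}\ge0$. By Griffiths' two inequalities, all mixed second derivatives of the logarithm of the Ising partition function in $(a,h,\lambda)$ are nonnegative. Subtracting $\sum\lambda_{xy}$ and sending $\lambda\to\infty$ on $W$ shows that $\log I$ is supermodular. Reversing the order of every coordinate preserves supermodularity, which handles the $\tau$ factor.

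Marginals of log-supermodular functions are log-supermodular, and log-supermodular densities are positively associated [15]. So the law of $a_U$ has all the stated properties. Given $a$, the FK-Ising measures are positively associated and increasing in their couplings and wirings [14, Chapters 3 and 4], and the properties pass to $Q^\xi$. ∎

We also use the inequality of Messager, Miracle-Solé and Pfister [17]. For any nonnegative couplings, any $\psi$ and any $k\in\mathbb Z^D$,
$$|\mu^\psi_D(e^{ik\cdot\theta})|\le\mu^0_D(\cos(k\cdot\theta)).\tag{3.1}$$

Given an edge set $H$ and disjoint $S_0,S_1\subset V$, let $Z(\varphi)$ be the XY partition function on $H$ with $\theta=0$ on $S_0$ and $\theta=\varphi$ on $S_1$. It is even and $2\pi$-periodic. Let $g:V\to\mathbb R$ equal $0$ on $S_0$ and $1$ on $S_1$, and write $\mathcal E(g)=\sum_{xy}(g_x-g_y)^2$. The standard spin-wave argument [19] gives
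$$Z(\varphi+h)Z(\varphi-h)\ge Z(\varphi)^2e^{-\beta h^2\mathcal E(g)}.\tag{3.2}$$
Indeed, substitute $\theta\mapsto\theta\pm hg$, apply Cauchy–Schwarz, and use $\cos(v+y)+\cos(v-y)\ge2\cos v-y^2$.

The two extreme environments are rotations of one another. Together with (3.2), this gives a strong mixing property for the unsigned variables.

**Lemma 3.2.** *Let $A,B\subset V$ be disjoint, and let $g$ equal $0$ on $A$ and $1$ on $B$. Then $P(X_A\in\cdot\mid X_B)$ is within a factor $e^{5\beta\mathcal E(g)}$ of $P(X_A\in\cdot)$. In particular, the factor is at most $C$ if $A$ has $\ell^\infty$-diameter at most $6R$ and $\operatorname{dist}(A,B)\ge R$.*

*Proof.* Assume both sets are nonempty. Let $H$ be the set of edges lying inside neither $A$ nor $B$. Let $\xi_A$ record $a$ on $A$ and the two wirings formed by the open edges of $X_A$, and define $\xi_B$ likewise.

The joint density of $(X_A,X_B)$ is a function of $X_A$, times a function of $X_B$, times $e^{\phi(\xi_A,\xi_B)}$. Here $e^\phi$ is $\mathcal W$, with edge sets $H$, integrated over the remaining coordinates. By Lemma 3.1, $\phi$ is supermodular.

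Let $+$ denote the maximal state of either set: $a=1$, the $\sigma$-wiring is complete and the $\tau$-wiring is empty. Let $-$ denote the minimal state. By supermodularity,
$$\phi(\xi_A,\xi_B)-\phi(\xi_A,-)-\phi(-,\xi_B)+\phi(-,-)$$
is increasing in each argument. Hence it lies in $[0,\Delta]$, where $\Delta$ is its value at $(+,+)$. Any two conditional laws of $X_A$ are therefore within a factor $e^{2\Delta}$.

In state $+$ the spins of the set are all $0$ or all $\pi$. In state $-$ they are all $\pi/2$ or all $-\pi/2$. By rotation invariance,
$$e^{\Delta}=\Big(\frac{Z(0)+Z(\pi)}{2Z(\pi/2)}\Big)^2.$$
Applying (3.2) with $\varphi\in\{0,\pi\}$ and $h=\pi/2$ gives $\Delta\le\beta\pi^2\mathcal E(g)/4$. For the last claim take $g=\min(1,\operatorname{dist}(\cdot,A)/R)$. ∎

**Lemma 3.3.** *Let $S_0,S_1\subset V\setminus U$ be disjoint and together contain all neighbors of $U$ in $V\setminus U$. Let $M$ be the number of $\sigma$-clusters of the graph $H_U$ that meet both $S_0$ and $S_1$. Put $p=1-Z(\pi)/Z(0)$, computed with the edge set $H_U$. Then for every full environment,*
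$$Q^\xi(M\ge k)\le p^k,\qquad\text{and}\qquad1-p\ge e^{-5\beta\mathcal E(g)}.$$
*The same holds for $\tau$-clusters.*

*Proof.* The second bound is (3.2) with $\varphi=0$ and $h=\pi$.

For the first, reveal the $\sigma$-clusters of the vertices of $S_0$ one at a time, with the values of $u$ on them, until $k-1$ clusters meeting $S_1$ have been found. Let $K$ be the revealed set, and let $H'$ be the set of edges of $H_U$ not meeting $K$. The conditional law is given by an environment for $U\setminus K$ with $H^\sigma=H'$ and $H^\tau=H_U$, reweighted by the factors $e^{-J_{xy}a_xa_y}$ of the closed edges leaving $K$. These factors are decreasing.

By Lemma 3.1, the chance of one more crossing can only grow if we drop these factors and pass to the environment with $H^\sigma=H^\tau=H'$, $a=1$ off $U\setminus K$, complete $\sigma$-wiring and empty $\tau$-wiring. There the chance equals $1-Z(\pi)/Z(0)$, computed with $H'$. This is because the bond expansions of $Z(0)$ and $Z(\pi)$ differ only in that the second forbids a crossing.

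Finally, (3.1) shows that the derivative of $\log(Z(0)/Z(\pi))$ in each coupling is nonnegative. So this chance is at most $p$. ∎

For $w\ge2$, call $U=\Lambda_{2w-1}(z)\setminus\Lambda_w(z)$ a **standard annulus**, with $S_0$ its inside and $S_1$ its outside. Here $\mathcal E(g)\le C$ can be achieved, so
$$P(M\ge k\mid X_{V\setminus U})\le(1-c)^k.\tag{3.3}$$

### 3.3. Proof strategy

By Lemma 3.2, the unsigned variables carry little information across an annulus. All other information is in the signs of the $N$ clusters that cross it. Prescribing these signs costs at most $n^{C(N+1)}$, while having $N$ crossing clusters costs $e^{cN^2}$.

Consequently, a bound $e^K$ on the density of $\mu^\psi_V$ improves to $e^{Ct\sqrt K}$ one scale further in. Iterating takes $K$ from $Cn$ down to $Ct^2$. Spreading the remaining cost over many scales then produces an annulus in which the density is $n^{o(1)}$. This gives Theorem 2.1. By Corollary 2.2, it then suffices to estimate spatial averages, which we do by concentration under $P$.

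## 4. Proof of Theorem 2.1

### 4.1. Crossing clusters

Write $\partial\Lambda_R=\Lambda_R\setminus\Lambda_{R-1}$. Consider an annulus $A=\Lambda_w(x)\setminus\Lambda_\ell(x)\subset V$. A **crossing cluster** is a $\sigma$- or $\tau$-cluster of $X_A$ that meets both $\partial\Lambda_{\ell+1}(x)$ and $\partial\Lambda_w(x)$. Let $N$ be the number of crossing clusters and $s\in\{\pm1\}^N$ their signs.

**Lemma 4.1.** *Given $X_{V\setminus\Lambda_\ell(x)}$ and $s$, the spins and bonds in $\Lambda_\ell(x)$ have a law $\kappa_{X_A,s}$ that depends only on $(X_A,s)$. It is the same under $P$ and under every $\mu^\psi_V$.*

*Proof.* Condition further on the signs outside $\Lambda_w(x)$ and on the signs of all clusters of $X_A$ that meet $\partial\Lambda_w(x)$. The remaining weight involves only the edges meeting $\Lambda_\ell(x)$. The signs on $\partial\Lambda_{\ell+1}(x)$ are constrained only to be constant on clusters of $X_A$ and to equal $s$ on the crossing ones. ∎

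**Proposition 4.2.** *Let $100\le R\le n/4$ and $A=\Lambda_{3R}\setminus\Lambda_{2R}$. Then*
$$P(N\ge m)\le Ce^{-cm^2}\quad\text{for all }m\ge0,\tag{4.1}$$
*and, almost surely, every sign pattern $s$ satisfies*
$$P(s\mid X_A)\ge R^{-C(N+1)}.\tag{4.2}$$

Since $P(E\mid X_A)=\sum_sP(s\mid X_A)\kappa_{X_A,s}(E)$, it follows that for every event $E$ determined in $\Lambda_{2R}$,
$$\max_s\kappa_{X_A,s}(E)\le R^{C(N+1)}P(E\mid X_A).\tag{4.3}$$

*Proof of (4.1).* By symmetry it suffices to treat the number $N^\sigma$ of crossing $\sigma$-clusters. Take an integer $w\in[2,R/12]$ and put $k=R/w$. There are at most $Ck^2$ points $z\in w\mathbb Z^2$ with $\Lambda_{2w}(z)\subset A$. Let $M_z$ count the $\sigma$-clusters crossing the standard annulus about $z$.

Each crossing cluster of $A$ visits $\Lambda_w(z)$ for at least $ck$ of these points, and then crosses the annulus about $z$. Distinct clusters of $A$ give distinct clusters there. Hence $ckN^\sigma\le\sum_zM_z$.

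Split the points into 25 classes, each with disjoint boxes $\Lambda_{2w}(z)$. By (3.3) and Hölder's inequality, $P(e^{c\sum M_z})\le e^{Ck^2}$. Therefore
$$P(N^\sigma\ge m)\le e^{Ck^2-ckm}.$$
As $N\le50R$, we may assume $C\le m\le50R$. Now choose $w$ so that $k$ is comparable to a small constant times $m$. ∎

*Proof of (4.2).* Fix $X_A$ and $s$, and consider the cycles $\Gamma=\partial\Lambda_{2R+1}$ and $\Gamma'=\partial\Lambda_{3R}$.

**Step 1: signs on the two cycles.** Give each vertex of $\Gamma$ the sign, according to $s$, of the first crossing $\sigma$-cluster met when going clockwise along $\Gamma$ from that vertex, inclusive. Use $+$ if there is none.

This sign is constant on each $\sigma$-cluster. Indeed, a non-crossing cluster meeting $\Gamma$ is disjoint from the connected set formed by $\Gamma'$ and the crossing $\sigma$-clusters. By planarity, its vertices on $\Gamma$ lie in a single gap between vertices of crossing clusters.

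Also by planarity, no two crossing $\sigma$-clusters interlace along $\Gamma$. A cyclic word on $N^\sigma$ letters with no interlacing has at most $2N^\sigma$ changes of letter, since some letter forms a single run and deleting it removes at most two changes. So the sign changes at most $2N^\sigma$ times.

Do the same on $\Gamma'$, and on both cycles for $\tau$. Define $f:\Gamma\cup\Gamma'\to\{\frac\pi4,\frac{3\pi}4,\frac{5\pi}4,\frac{7\pi}4\}$ so that $\cos f$ and $\sin f$ have these $\sigma$- and $\tau$-signs. The set $\Sigma$ of endpoints of cycle edges across which $f$ changes has size at most $8N$.

**Step 2: extending $f$.** Put $f=\pi/4$ off $\Lambda_{4R-1}$. Give each edge $e$ of $\Lambda_{4R}$ the length
$$\frac1R+\frac1{1+\operatorname{dist}(e,\Sigma)}.$$
Two points of $\Gamma\cup\Gamma'\cup\partial\Lambda_{4R}$ with different values of $f$ are at distance at least $c$ in this metric. This is clear if they lie on different cycles. If they lie on the same cycle, at $\ell^\infty$-distance $d$, then $\Sigma$ comes within $2d$ of them. The first $d$ edges of any path between them then have length at least $1/(1+3d)$ each.

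Extend $f$ to a real-valued $C$-Lipschitz function for this metric. Summing the squared lengths gives
$$\mathcal E(f)\le C(N+1)\log R.$$

**Step 3: separating the signs.** Call an edge not inside $A$ **steep** if $f$ changes by at least $\pi/6$ across it. There are at most $C\mathcal E(f)$ steep edges. Let $P'$ be the free measure with zero couplings on them. Comparing weights and partition functions gives
$$P(\cdot\mid X_A)\ge e^{-C\mathcal E(f)}P'(\cdot\mid X_A).$$
Under $P'$, steep edges are closed. Let
$$U^\sigma=\{x\in V\setminus A:|\cos f_x|<\tfrac12\},\qquad U^\tau=\{x\in V\setminus A:|\sin f_x|<\tfrac12\}.$$
Let $E^\sigma$ be the event that no $\sigma$-open path in $H_{U^\sigma}$ joins $\{\cos f\ge\frac12\}$ to $\{\cos f\le-\frac12\}$. Define $E^\tau$ analogously. Lemma 3.3, with $g$ the truncation of $\frac12-\cos f$ to $[0,1]$, gives
$$P'(E^\sigma\mid X_{V\setminus U^\sigma})\ge e^{-C\mathcal E(f)},$$
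and likewise for $\tau$. A non-steep edge meeting $U^\tau$ does not meet $U^\sigma$, so $E^\tau$ is determined by $X_{V\setminus U^\sigma}$. Hence $P'(E^\sigma\cap E^\tau\mid X_A)\ge e^{-C\mathcal E(f)}$.

Suppose both events occur and all steep edges are closed. A non-steep edge outside $A$ cannot join $\{\cos f\ge\frac12\}$ to $\{\cos f\le-\frac12\}$. So a $\sigma$-open excursion out of $A$ starts and ends at points where $\cos f$ has the same sign. By Step 1, that sign is also preserved along $\sigma$-open paths inside $A$ between points of $\Gamma\cup\Gamma'$.

Thus crossing $\sigma$-clusters with opposite signs in $s$ are not connected in $V$, and the same holds for $\tau$. Given such an $X_V$, the pattern $s$ has $P$-probability at least $2^{-N}$. ∎

### 4.2. Domination

Say that $\nu=\mu^\psi_V$ is **$(K,\varepsilon)$-dominated at radius $R$** if
$$\nu(E)\le e^KP(E)+\varepsilon$$
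for all events $E$ determined by $X_{\Lambda_R}$. The same bound then holds for $[0,1]$-valued functions of $X_{\Lambda_R}$.

**Lemma 4.3.** *Let $R\ge100$, $T\ge1$ and $K\ge1$, with $4^TR\le n$. There is a probability measure $\Pi$ such that, whenever $\nu=\mu^\psi_V$ is $(K,\varepsilon)$-dominated at radius $4^TR$:*

*(i) $\nu$ is $\big(C\sqrt{K/T+1}\,\log(4^TR),\ \varepsilon+e^{-K}\big)$-dominated at radius $R$;*

*(ii) $\nu(E)\le e^{C(K/T+1)}\Pi(E)+\varepsilon+e^{-K}$ for all events $E$ determined by the spins in $\Lambda_R$.*

*Proof.* For $0\le j<T$, let $R_j=4^jR$ and $A_j=\Lambda_{3R_j}\setminus\Lambda_{2R_j}$. Let $N_j$ be the number of crossing clusters of $A_j$. Put $L=4K/T+C_0$ with $C_0$ large.

Suppose $B_j$ is determined by $X_{A_j}$ and $P(B_j)\le2e^{-L}$. By Lemma 3.2, the $P$-probability that at least half of the $B_j$ occur is at most $2^T(Ce^{-L})^{T/2}\le e^{-2K}$. Its $\nu$-probability is then at most $\varepsilon+e^{-K}$. So for every event $E$,
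$$\nu(E)\le\varepsilon+e^{-K}+\frac2T\sum_j\nu(E\setminus B_j).\tag{4.4}$$

For (i), take $B_j=\{N_j>C\sqrt L\}$, which is allowed by (4.1). If $E$ is determined by $X_{\Lambda_R}$, then Lemma 4.1, (4.3) and Lemma 3.2 give $\nu(E\setminus B_j)\le R_j^{C\sqrt L}P(E)$.

For (ii), define measures
$$\Pi_j(E)=P\Big(\mathbf 1_{N_j\le L}\sum_s\kappa_{X_{A_j},s}(E)\Big).$$
They are nonzero, have total mass at most $2^L$, and do not depend on $\psi$. Given $E$, let $B_j$ be the event that $N_j>L$ or $\sum_s\kappa_{X_{A_j},s}(E)>e^L\Pi_j(E)$. By (4.1) and Markov's inequality, $P(B_j)\le2e^{-L}$. By Lemma 4.1, $\nu(E\setminus B_j)\le e^L\Pi_j(E)$. Take $\Pi$ proportional to $\sum_j\Pi_j$ and apply (4.4). ∎

From now on, $n_1=\lfloor n/(20t^2)\rfloor$.

**Proposition 4.4.** *For every $\psi$ and every event $E$ determined by the spins and bonds in $\Lambda_{n_1}$,*
$$\mu^\psi_V(E)\le e^{Ct^2}P(E)+e^{-t^2}.$$

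*Proof.* The measure $\nu=\mu^\psi_V$ is $(K_0,0)$-dominated at radius $n$, with $K_0=Cn$. Apply Lemma 4.3(i) with $T=1$ a total of $\lceil\log_2t\rceil$ times. We may take $K_{i+1}=C_1t\sqrt{K_i}$ with $C_1\ge2$, so that
$$K_i=(C_1t)^2\big(K_0/(C_1t)^2\big)^{2^{-i}}\ge4t^2.$$
It follows that $\nu$ is $(Ct^2,e^{-2t^2})$-dominated at radius $4n_1$.

To include the signs, let $A=\Lambda_{3n_1}\setminus\Lambda_{2n_1}$ and $m=C_2t$ with $C_2$ large. By (4.1), $\nu(N>m)\le2e^{-2t^2}$. The function $h=\mathbf 1_{N\le m}\max_s\kappa_{X_A,s}(E)$ depends only on $X_A$. By Lemma 4.1 and (4.3),
$$\nu(E,\,N\le m)\le\nu(h)\le e^{Ct^2}P(h)+e^{-2t^2}\le e^{Ct^2}n^{C(m+1)}P(E)+e^{-2t^2}.\qquad∎$$

*Proof of Theorem 2.1.* Let $T=\lceil t^{4/5}\rceil$ and $R=\lfloor n_1/16^T\rfloor$. By Proposition 4.4 and Lemma 4.3(i), every $\mu^\psi_V$ is $(Ct^{8/5},2e^{-t^2})$-dominated at radius $4^TR$. Lemma 4.3(ii) now gives the theorem with $n'=R-1$. ∎

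## 5. From averages to a single point

Let $B=\Lambda_{\lfloor n_1/2\rfloor}$, and let $\nu=\mu^\psi_V$ with $\psi$ arbitrary. We bound averages over $B$ uniformly in $\psi$. These bounds are then used in Corollary 2.2, with $n'$ in place of $n$.

**Lemma 5.1.** *Let $1\le w\le n_1/4$. For $x\in B$, let $Y_x\in[-2,2]$ be a function of $X_{\Lambda_w(x)}$ with $P(Y_x\mid X_{V\setminus\Lambda_w(x)})\le p$. Then*
$$\frac1{|B|}\sum_{x\in B}\nu(Y_x)\le p+\frac{Ctw}{n_1}.$$

*Proof.* Split $B$ into residue classes modulo $2w+1$. Each class has $M\ge c(n_1/w)^2$ points, whose boxes are disjoint and lie in $\Lambda_{n_1}$. By Azuma's inequality, the average over a class exceeds $p+yt/\sqrt M$ with $P$-probability at most $e^{-cy^2t^2}$. Take $y$ to be a large constant and apply Proposition 4.4. ∎

### 5.1. The power law

**Lemma 5.2.** *If $E$ is determined by the spins in $\Lambda_r(x)$ and $\Lambda_r(x)\subset\Lambda_\ell(x)\subset V$, then*
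$$|P(E\mid X_{V\setminus\Lambda_\ell(x)})-P(E)|\le C(r/\ell)^\alpha.$$

*Proof.* Center all boxes at $x$. Let $o(\ell)$ be the oscillation of $P(E\mid X_{V\setminus\Lambda_\ell})$, which is non-increasing in $\ell$. It suffices to prove $o(4R)\le(1-c)\,o(2R)$ for $R\ge\max(r,100)$.

Let $A=\Lambda_{3R}\setminus\Lambda_{2R}$. Split it into two concentric annuli of comparable widths, and apply Lemma 3.3 to $\sigma$ in one and to $\tau$ in the other. This gives $P(N=0)\ge c$.

On $\{N=0\}$, the variable $P(E\mid X_{V\setminus\Lambda_{2R}})$ is a function of $X_A$, by Lemma 4.1. By Lemma 3.2, every conditional law of $X_A$ given $X_{V\setminus\Lambda_{4R}}$ is at least $cP(X_A\in\cdot)$. These laws thus share a common part of mass at least $c$ on $\{N=0\}$, and that part does not contribute to $o(4R)$. ∎

*Proof of (1.1) and of the second part of Theorem 1.3.* Let $q=(n_1/r)^{1/3}$, and suppose that $q$ exceeds a large constant. Put $\ell=\lceil qr\rceil$ and $w=\lceil q^2r\rceil$. Let $Y_x$ indicate that $\Lambda_w(x)\setminus\Lambda_\ell(x)$ has a crossing cluster. By Lemmas 4.1 and 5.2,
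$$\operatorname{dist}_{\rm TV}\big(\nu|_{\Lambda_r(x)},P|_{\Lambda_r(x)}\big)\le\nu(Y_x)+Cq^{-\alpha}.$$
Applying (3.3) in disjoint concentric annuli gives $P(Y_x\mid X_{V\setminus\Lambda_w(x)})\le Cq^{-\alpha}$. By Lemma 5.1, the average of these distances over $B$ is at most $Ct(r/n_1)^\alpha$.

Use this estimate at size $n'$, and apply Corollary 2.2 to the indicators of events in $\Lambda_r(x)$, centered by the free measure of $\Lambda_{n'}$. Let $\delta_{r,2n}(x)$ be the analogue of $\delta_{r,2n}$ centered at $x$. Since $\Lambda_n\subset\Lambda_{2n}(x)$, the average of $\delta_{r,2n}(x)$ over a box that does not depend on $J$ is at most $e^{Ct^{4/5}}(r/n)^\alpha$. If $r$ is too large for the argument, this bound is trivial.

For couplings with a translation-invariant law, including constant ones, $\mathbb E\,\delta_{r,2n}(x)$ does not depend on $x$. Since $\delta_{r,n}$ is non-increasing in $n$, (1.1) follows in expectation. Moreover $\delta_{r,n}\to0$ almost surely for every $r$, which gives uniqueness. ∎

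### 5.2. The current

*Proof of Theorem 1.2.* Given signs $\epsilon_x$, let $S=\sum_{x\in B}\epsilon_x\sin(\theta_x-\theta_{x+e_1})$. We use a Gaussian bound as in [2]. Write
$$\beta\cos v\pm\lambda\sin v=\sqrt{\beta^2+\lambda^2}\,\cos(v\mp\varphi).$$
The Fourier coefficients of $e^{J\cos v}$ are nonnegative, so removing the phases $\varphi$ increases the free partition function. As $\sqrt{\beta^2+\lambda^2}\le\beta+\lambda^2/(2\beta)$, we obtain $P(e^{\lambda S})\le e^{\lambda^2|B|/(2\beta)}$.

Proposition 4.4 now gives $\nu(S)\le Ct\sqrt{|B|}$. Choosing the signs suitably,
$$\frac1{|B|}\sum_{x\in B}\big|\nu(\sin(\theta_x-\theta_{x+e_1}))\big|\le\frac{Ct}{n_1}.$$
Corollary 2.2 and translation invariance give the upper bound.

The lower bound rests on a finite-size criterion as in [4]. Let $p$ be the quantity of Lemma 3.3 for a standard annulus with $w=2n+10$, and let the box $V$ now be arbitrarily large. A long $\sigma$-open path from the origin crosses the standard annuli about the points of a self-avoiding path in $w\mathbb Z^2$, of some length $k$ proportional to its diameter. At least $k/25$ of these annuli have disjoint boxes. So the probability of such a path is at most $C4^kp^{k/25}$.

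The free two-point function is at most twice the $\sigma$-connection probability. It would therefore decay exponentially if $p\le5^{-25}$. For $\beta\ge\beta_c$ we conclude that $\log Z(0)-\log Z(\pi)\ge c$.

Shifting all spins outside $\Lambda_{\lfloor3w/2\rfloor}$ by $\varphi$ expresses $(\log Z)'(\varphi)$ as $\beta$ times a sum of mean currents over the at most $Cn$ edges leaving that box. The box of radius $n$ about an endpoint of any such edge lies inside the annulus. So each of these currents is at most $j_n$ in absolute value, and $c\le Cnj_n$. ∎

### 5.3. The number of extremal measures

*Proof of the first part of Theorem 1.3.* Let $R_i=4^{2^i}$, so that $R_{i+1}=4^{2^i}R_i$. Fix a large $i$, and take $n=R_I^2$ with $I$ much larger than $i$. By Proposition 4.4, every $\mu^\psi_V$ is $(k_I2^I,e^{-t^2})$-dominated at radius $R_I$, with $k_I=C2^I$.

Apply Lemma 4.3(i) with $T=2^j$ for $j=I-1,\dots,i$. This gives domination at radius $R_j$ with $K=k_j2^j$, where $k_j=C_3\sqrt{k_{j+1}}$ and $C_3\ge1$. For $I$ large, $k_i\le2C_3^2$. The accumulated error is at most $e^{-t^2}+\sum_{j>i}e^{-2^j}$.

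Lemma 4.3(ii) with $T=2^{i-1}$ now yields a probability measure $\Pi$ and a constant $C_4$, independent of $i$, such that
$$\nu(E)\le C_4\Pi(E)+\tfrac14$$
for all events $E$ determined by the spins in $\Lambda_{R_{i-1}}$. This holds for every $\nu=\mu^\psi_V$, and hence for every Gibbs measure.

Distinct extremal Gibbs measures are mutually singular [13, Theorem 7.7]. Given $k$ of them, we can take $i$ large and find $k$ disjoint such events, each having probability at least $3/4$ under its own measure. Then $k\le2C_4$. ∎

## 6. The exponent

In this section the model is homogeneous, $r$ is fixed, and constants may depend on $r$. Put $\rho=r+1$. We prove that, for $\rho<\ell\le n$,
$$\delta_{r,n}\le Cm_n+e^{Ct^{4/5}}\big(m_\ell^2+\ell/n\big).\tag{6.1}$$

Let us first deduce (1.2). For $x=(2n+2,0)$, condition on the spins outside $\Lambda_n\cup\Lambda_n(x)$. By (3.1), the two-point function between $0$ and $x$ is at most $m_n^2$. So $m_n\ge cn^{-1/2}$ when $\beta\ge\beta_c$, and the right side of (1.2) equals $-\zeta$ for some $\zeta\le1/2$.

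Taking $\ell=\lfloor\sqrt n\rfloor$ in (6.1) gives $\delta_{r,n}\le n^{-\zeta+o(1)}$. Together with $\delta_{r,n}\ge m_n$, this proves (1.2). If $m_n=n^{-\zeta+o(1)}$ with $\zeta<1/2$, then $\ell=\lfloor n^{1/(1+2\zeta)}\rfloor$ gives $\delta_{r,n}\le Cm_n$.

*Proof of (6.1).* Let $p_\ell$ be the quantity of Lemma 3.3 for $U=\Lambda_\ell\setminus\Lambda_\rho$, with $S_0$ the inside and $S_1$ the outside. For a constant boundary condition, we extend $\mu^\varphi_{\Lambda_\ell}$ by bonds on all edges meeting $\Lambda_\ell$.

**Step 1: $p_\ell\le Cm_\ell$.** Under $\mu^0_{\Lambda_\ell}$, the magnetization $m_\ell$ is the expectation of $a_0$ on the event that $0$ is $\sigma$-connected to the outside. With probability at least $c$, we have $a\ge\frac12$ on $\Lambda_\rho$ and all edges inside $\Lambda_\rho$ are $\sigma$-open.

Given any such $X_{\Lambda_\rho}$, the law of $(a_U,\omega^\sigma)$ is within a bounded factor of its law in the maximal full environment. Indeed, only boundedly many edge weights and wirings differ, each by a bounded factor. In the maximal environment the crossing probability is $p_\ell$. Hence $m_\ell\ge cp_\ell$.

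**Step 2: the odd part.** Let $E$ be an event determined by the spins in $\Lambda_r$. Then $\mu^\psi_{\Lambda_n}(E)=\mu^\psi_{\Lambda_n}(G)$, where $G(\theta)=\mu^\theta_{\Lambda_r}(E)$. This function depends on the spins in $\Lambda_\rho$, and its derivatives of each order are bounded uniformly in $E$.

Write $G=F+F'$, where $F(\theta)=\frac12(G(\theta)+G(\theta+\pi))$. The Fourier coefficients of $F'$ have bounded absolute sum, and are supported on vectors $k$ with $\sum_xk_x$ odd.

Under $\mu^0_{\Lambda_n}$, given that $\Lambda_\rho$ is not $\sigma$-connected to the outside, the law of the spins in $\Lambda_\rho$ is invariant under $\theta\mapsto\theta+\pi$. So $\mu^0_{\Lambda_n}(\cos(k\cdot\theta))\le p_n$ for these $k$. By (3.1) and Step 1, $|\mu^\psi_{\Lambda_n}(F')|\le Cm_n$.

**Step 3: the even part in a full environment.** Call a function of the spins in $\Lambda_\rho$ **even** if it is invariant under $\theta\mapsto\theta+\pi$. We claim that every even $Y$ with $|Y|\le1$ satisfies
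$$|\mu^0_{\Lambda_\ell}(Y)-\mu^{\pi/2}_{\Lambda_\ell}(Y)|\le2p_\ell^2.\tag{6.2}$$
As in [7], rotate by $\pi/4$ and compare the boundary conditions $\pm\pi/4$. They differ by a flip of all $\tau$-signs.

Given the unsigned variables, this flip does not change the conditional mean of an even function if $\Lambda_\rho$ is not $\tau$-connected to the outside. Nor does it if $\Lambda_\rho$ is not $\sigma$-connected to the outside, because for an even function it amounts to a flip of all $\sigma$-signs. By Lemma 3.3 and positive association, both connections occur with probability at most $p_\ell^2$. This proves (6.2).

Now let $\xi$ be a full environment for $\Lambda_\ell$, and give the clusters, after wiring, independent uniform signs. On even functions, the maximal and minimal environments agree with $\mu^0_{\Lambda_\ell}$ and $\mu^{\pi/2}_{\Lambda_\ell}$. Couple $Q^\xi$ monotonically with the maximal one.

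Apply (6.2) to $2u_x/\pi$, $\sigma_x\sigma_y$ and $\tau_x\tau_y$ for $x,y\in\Lambda_\rho$. The means of the last two are connection probabilities. So, under the coupling, the values $u_x$ differ by at most $Cp_\ell^2$ in mean, and the connections among vertices of $\Lambda_\rho$ differ with probability at most $Cp_\ell^2$.

The conditional mean of $F$ given the unsigned variables depends only on these connections and on $u$ in $\Lambda_\rho$, and it is Lipschitz in $u$. Hence, with $\bar F=\mu^0_{\Lambda_\ell}(F)$ and $F_x$ the translate of $F$ by $x$,
$$\big|P(F_x\mid X_{V\setminus\Lambda_\ell(x)})-\bar F\big|\le Cp_\ell^2.\tag{6.3}$$

**Step 4: averaging.** Suppose $w=\ell+1\le n_1/4$. For $x\in B$, let $\mathcal U_x$ be the event that two distinct clusters of $X_{\Lambda_w(x)}$, of any types, join $\Lambda_\rho(x)$ to $\partial\Lambda_w(x)$. By Lemma 3.3 and positive association,
$$P(\mathcal U_x\mid X_{V\setminus\Lambda_\ell(x)})\le3p_\ell^2.$$
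Let $\tilde F_x$ be the mean of $F_x$ when the clusters of $X_{\Lambda_w(x)}$ receive independent uniform signs.

Under $P$ or $\nu=\mu^\psi_V$, condition on $X_V$ and on the signs of those clusters of $X_{\Lambda_w(x)}$ that meet $\partial\Lambda_w(x)$. The other clusters of $X_{\Lambda_w(x)}$ then have independent uniform signs. Off $\mathcal U_x$, at most one conditioned sign affects $\Lambda_\rho(x)$, and it is irrelevant because $F$ is even. So the conditional mean of $F_x$ differs from $\tilde F_x$ by at most $\mathbf 1_{\mathcal U_x}$.

Let $\epsilon_x$ be the sign of $\nu(F_x)-\bar F$, and put $Y_x=\epsilon_x(\tilde F_x-\bar F)+\mathbf 1_{\mathcal U_x}$. Then $|\nu(F_x)-\bar F|\le\nu(Y_x)$. By (6.3), Lemma 5.1 applies with $p=Cp_\ell^2$, so
$$\frac1{|B|}\sum_{x\in B}|\nu(F_x)-\bar F|\le Cm_\ell^2+\frac{Ct\ell}{n_1}.$$
By Corollary 2.2 and translation invariance,
$$\sup_\psi\big|\mu^\psi_{\Lambda_{2n}}(F)-\bar F\big|\le e^{Ct^{4/5}}\big(m_\ell^2+\ell/n\big).$$
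This bound is trivial if $\ell$ is too large for the argument. Using it with $\lfloor n/2\rfloor$ in place of $n$, together with Step 2, proves (6.1) and completes the proof of Theorem 1.1. ∎

## References

1. M. Aizenman, On the number of incipient spanning clusters, *Nuclear Phys. B* 485 (1997).
2. J. Bricmont and J.-R. Fontaine, Correlation inequalities and contour estimates, *J. Stat. Phys.* 26 (1981).
3. J. Bricmont, J.-R. Fontaine and L. J. Landau, On the uniqueness of the equilibrium state for plane rotators, *Comm. Math. Phys.* 56 (1977).
4. L. Chayes, Discontinuity of the spin-wave stiffness for the two-dimensional XY model, *Comm. Math. Phys.* 197 (1998).
5. T. H. Colding and W. P. Minicozzi II, Harmonic functions on manifolds, *Ann. of Math.* 146 (1997).
6. L. Coquille and Y. Velenik, A finite-volume version of Aizenman–Higuchi theorem for the 2d Ising model, *Probab. Theory Related Fields* 153 (2012).
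7. L. D'Alimonte and P. Lammers, Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas, arXiv:2603.28734.
8. P. Dario and C. Garban, Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments, *Comm. Math. Phys.* 406 (2025).
9. R. L. Dobrushin and S. B. Shlosman, Absence of breakdown of continuous symmetry in two-dimensional models of statistical physics, *Comm. Math. Phys.* 42 (1975).
10. D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, *Comm. Math. Phys.* 399 (2023).
11. J. Fröhlich and C.-E. Pfister, Spin waves, vortices, and the structure of equilibrium states in the classical XY model, *Comm. Math. Phys.* 89 (1983).
12. J. Fröhlich and T. Spencer, The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, *Comm. Math. Phys.* 81 (1981).
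13. H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter, 1988.
14. G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
15. S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).
16. O. A. McBryan and T. Spencer, On the decay of correlations in SO(n)-symmetric ferromagnets, *Comm. Math. Phys.* 53 (1977).
17. A. Messager, S. Miracle-Solé and C.-E. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, *Comm. Math. Phys.* 58 (1978).
18. OpenAI, Critical center magnetization in the planar XY model, preprint, 2026.
19. C.-E. Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems, *Comm. Math. Phys.* 79 (1981).
20. G. Ray and Y. Spinka, Proper 3-colorings of $\mathbb Z^2$ are Bernoulli, arXiv:2004.00028.
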